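\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\del\dbar}
\newcommand{\nb}{\overline{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title[Collapsing products and pluriclosed flow]{Collapsing products and the maximal existence time of pluriclosed flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

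\begin{abstract}
Streets and Tian conjectured that pluriclosed flow stays smooth for as long as its Aeppli class contains a metric. We prove this on every compact complex manifold which admits a K\"ahler metric, in all dimensions and for arbitrary pluriclosed initial data. The main step is an estimate for the finite part of a weighted scalar curvature on a collapsing product like those in the work of Collins--Yau on geodesics for the deformed Hermitian-Yang-Mills equation. We also prove that the flow converges exponentially to the Calabi-Yau metric when $c_1=0$, and that the normalized flow converges to the singular K\"ahler-Einstein metric when the canonical bundle is nef and big. Finally, we deduce the corresponding results for the generalized K\"ahler-Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

The K\"ahler-Ricci flow is useful in complex geometry largely because its singular time can be read off from cohomology. By work of Cao \cite{Cao}, Tsuji \cite{Ts} and Tian--Zhang \cite{TZ}, the flow starting from $\omega_0$ is smooth precisely while $[\omega_0]-2\pi t\,c_1(X)$ is a K\"ahler class.

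Streets--Tian \cite{ST1} extended this flow to Hermitian metrics which are \emph{pluriclosed}, meaning that $\del\dbar\omega=0$. Their equation is
\begin{equation}\label{eq: PCF}
\frac{\del\omega}{\del t}=-\rho_B^{1,1}(\omega),
\end{equation}
where $\rho_B$ is the Ricci form of the Bismut connection. Up to diffeomorphisms it is the renormalization group flow of a sigma model with $B$-field \cite{ST2}. It preserves generalized K\"ahler geometry \cite{ST3}, and it is the basis of a program for the geometrization of complex surfaces \cite{S4}. A pluriclosed metric has a class in the Aeppli group $H^{1,1}_A(X,\mathbb R)$ of real $\del\dbar$-closed $(1,1)$ forms modulo those of the form $\dbar a+\del\bar a$. This class moves linearly, so the flow cannot be continued to the time
\[
t^*(\omega_0)=\sup\{t>0:\ [\omega_0]-2\pi t\,c_1(X)\ \text{contains a pluriclosed metric}\}.
\]
The central analytic problem of the subject is the following.

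\begin{conj}[Streets--Tian \cite{ST2}]\label{conj: ST}
On a compact complex manifold, the solution of \eqref{eq: PCF} starting from a pluriclosed metric $\omega_0$ exists smoothly on $[0,t^*(\omega_0))$.
\end{conj}

Earlier results assume special geometry of either the manifold or the initial metric. For arbitrary initial data, Streets treated manifolds of non-positive bisectional curvature, including tori \cite{S1}, and manifolds with globally generated cotangent bundle \cite{S2}. Garcia-Fernandez--Jordan--Streets \cite{GJS} treated Bismut-flat backgrounds and minimal non-K\"ahler surfaces of non-negative Kodaira dimension. For generalized K\"ahler initial data there are results on surfaces with split tangent bundle \cite{S3} and on Calabi-Yau manifolds \cite{AS, AFSU}. On toric Fano manifolds with invariant data, long time existence is due to Apostolov--Streets--Ustinovskiy \cite{ASU}, and convergence was recently studied by Huang--Zhu \cite{HZ}. To our knowledge the conjecture was open for general initial data even on $\mathbb{CP}^2$ and on K3 surfaces.

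We prove it whenever the underlying manifold is of K\"ahler type.

\begin{thm}\label{thm: main}
Let $X$ be a compact complex manifold admitting a K\"ahler metric, and let $\omega_0$ be any pluriclosed metric on $X$. Then the maximal smooth solution of \eqref{eq: PCF} starting from $\omega_0$ is defined exactly on $[0,t^*(\omega_0))$.
\end{thm}

This covers all projective manifolds and all compact complex surfaces with even first Betti number. There is no assumption on curvature, on symmetry, or on the size of $d\omega_0$. The estimates also determine the limit of the flow in two basic cases.

\begin{thm}\label{thm: conv}
Let $X,\omega_0$ be as in Theorem~\ref{thm: main}.
\begin{enumerate}
\item If $K_X$ is nef and big, then $\omega(t)/t$ converges smoothly on compact subsets of the ample locus of $K_X$ to the singular K\"ahler-Einstein metric. If $K_X$ is ample, the convergence is smooth on $X$.
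\item If $c_1(X)=0$ in $H^2(X,\mathbb R)$, then $\omega(t)$ converges exponentially in every $C^k$ norm to the unique Ricci-flat K\"ahler metric in the Aeppli class of $\omega_0$.
\end{enumerate}
\end{thm}

Our argument needs a K\"ahler reference metric, and we do not prove Conjecture~\ref{conj: ST} on manifolds which have none. Nor do we address convergence on Fano manifolds.

Let us describe the difficulty. One can write
\[
\omega(t)=\hat\omega_t+\ddb v+\sqrt{-1}(\del\bar\alpha-\dbar\alpha)
\]
with $\hat\omega_t$ K\"ahler, $v$ a function and $\alpha$ a $(1,0)$ form. In a suitable gauge $v$ is a barrier which controls the curvature of the background, just as for the K\"ahler-Ricci flow. However, $\del_tv$ then contains the term $q=2\re\dv\alpha$, which has no sign. The upper bound for $v$, immediate in the K\"ahler case, is lost.

We recover it using an estimate resembling one of Collins--Yau \cite{CY}. They study a degenerate equation through the product of $X$ with an annulus of size $\epsilon$. Second derivatives blow up like $\epsilon^{-2}$ in the thin direction, but the blow-up does not spread to the directions along $X$, where a maximum principle holds with constants independent of $\epsilon$. We use $\alpha$ to attach such a thin direction to $X$, forming the metrics
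\[
g_\epsilon=g+\epsilon^2|dw+\alpha|^2\qquad\text{on } X\times(\mathbb C/2\pi\sqrt{-1}\mathbb Z).
\]
The term $\dv\alpha$ becomes a component of the Lee form of $g_\epsilon$. It is detected by a weighted scalar curvature $\mathcal S$ whose weight has slope proportional to $\lambda$ in the thin direction. The divergent part of $\mathcal S$ is the constant $-\lambda^2\epsilon^{-2}$, and we show that the finite part obeys a maximum principle on $X$.

\begin{thm}\label{thm: introEst}
Along the flow there are a bounded function $\phi$ and a constant $C$, independent of time, such that for every $\lambda\in\mathbb R$
\[
\lim_{\epsilon\to0}\left(\mathcal S(g_\epsilon,\phi-4\lambda\re w)+\frac{\lambda^2}{\epsilon^2}\right)\geq-C(1+\lambda^2).
\]
\end{thm}

Let $\Lambda$ be the largest eigenvalue of $g^{-1}$. After integration in time, this estimate gives $v\leq C\lambda+\frac n\lambda\log\Lambda$ for \emph{every} $\lambda\geq1$. On the other hand, the maximum principle gives $\log\Lambda\leq Av+C$. As with the spatial estimate of \cite{CY}, this step treats one block of a larger matrix and needs no gradient bound. Taking $\lambda=2nA$ closes the argument.

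Several ingredients come from earlier work. The reduction of the flow to a $(1,0)$ form, the bound for $\del\alpha$, and the Schwarz lemma for pluriclosed flow are due to Streets \cite{S1}. The case $\lambda=0$ of Theorem~\ref{thm: introEst} is a Hermitian form of his scalar curvature monotonicity \cite{S5}, which extends a formula of Perelman \cite{P}. For Ricci flow, Bamler--Zhang \cite{BZ} used scalar curvature in a related way to control the Laplacian of a solution of the heat equation. The passage from metric bounds to higher regularity is due to \cite{S1, JS, GJS}; we include a proof because we need a local statement.

In Section~\ref{sec: frame} we fix the gauge and introduce the collapsing products. Section~\ref{sec: prelim} collects Bochner formulas and bounds for the torsion potential. Theorem~\ref{thm: introEst} is proved in Section~\ref{sec: scalar}, and the metric is estimated in Section~\ref{sec: metric}. Section~\ref{sec: exist} completes the proof of Theorem~\ref{thm: main}, and Section~\ref{sec: canon} proves Theorem~\ref{thm: conv}. Section~\ref{sec: GK} treats generalized K\"ahler structures.

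\section{The cohomological framework, gauge fixing, and collapsing products}\label{sec: frame}

Throughout, $X$ is compact and connected, has dimension $n\geq2$, and admits a K\"ahler metric. For a Hermitian metric $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ let $\nabla$ be the Chern connection, and put
\[
\Gamma_{ij}^p=g^{p\bar q}\del_ig_{j\bar q},\qquad T_{ij\bar k}=\del_ig_{j\bar k}-\del_jg_{i\bar k},\qquad \tau_i=g^{j\bar k}T_{ij\bar k}.
\]
Thus $\del\omega^{n-1}=\tau\wedge\omega^{n-1}$. Repeated lower indices are summed in a unitary frame, and the squared norm of a tensor is the sum of the squared moduli of its components in such a frame. Inside norms, $\nabla$ and $\nb$ denote the $(1,0)$ and $(0,1)$ derivatives. We write $\Delta=g^{i\bar j}\del_i\del_{\bar j}$ and $\Box=\del_t-\Delta$, and a dot denotes $\del_t$. For a $(1,0)$ form $\eta$ set
\[
(L\eta)_{i\bar j}=\del_{\bar j}\eta_i+\del_i\overline{\eta_j},\qquad(\del\eta)_{ij}=\del_i\eta_j-\del_j\eta_i,\qquad \dv\eta=g^{i\bar j}\del_{\bar j}\eta_i .
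\]
In this notation \eqref{eq: PCF} is the case $\mu=0$ of
\begin{equation}\label{eq: flow}
h:=\del_tg=\del\dbar\log\det g-L\tau-\mu g .
\end{equation}
We also use $\mu=1$. If $g(t)$ solves the equation with $\mu=0$, then $e^{-t}g(e^t-1)$ solves it with $\mu=1$. By \cite{ST1}, pluriclosed initial data give a unique smooth pluriclosed solution for a short time.

\begin{lem}\label{lem: cone}
Every pluriclosed metric on $X$ has the form $g=\hat g+L\alpha$ with $\hat g$ a K\"ahler metric.
\end{lem}

\begin{proof}
Apply the $\del\dbar$-lemma to the $d$-closed form $\del\omega$. This gives $g=\hat g+L\alpha$ with $\hat\omega$ real and closed. Put $b=-\sqrt{-1}\del\alpha$. Then
\begin{equation}\label{eq: symp}
\varpi:=\omega+b+\bar b=\hat\omega+\sqrt{-1}\,d(\bar\alpha-\alpha).
\end{equation}
On an irreducible subvariety $V$ of dimension $p>0$, the form $\varpi^p$ is $\omega^p$ plus positive multiples of the non-negative forms $\omega^{p-2k}\wedge b^k\wedge\bar b^k$. Hence $\int_V\hat\omega^p>0$. The same holds after adding any non-negative multiple of a K\"ahler form to both $\omega$ and $\hat\omega$. By Demailly--P\u aun \cite{DP}, the K\"ahler cone is a connected component of the set of classes having positive volume on every subvariety. So $\hat\omega+\ddb f>0$ for some real $f$, and we replace $\alpha$ by $\alpha-\frac12\del f$.
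\end{proof}

Write $g_0=\hat g_0+L\alpha_0$ with $\hat g_0$ K\"ahler. Fix a smooth volume form $\Omega$, and set
\[
\chi=\ddb\log\Omega,\qquad F=\log\frac{\omega^n}{\Omega}.
\]
Define closed forms $\hat\omega_t$, starting from $\hat\omega_0$, by $(\del_t+\mu)\hat\omega_t=\chi$. They need not be positive.

\begin{lem}\label{lem: gauge}
For as long as the flow exists, there are a smooth $(1,0)$ form $\alpha$ and a smooth real function $v$, with $\alpha(0)=\alpha_0$ and $v(0)=0$, such that
\begin{equation}\label{eq: gauge}
(\del_t+\mu)\alpha=-\tau+\del\dv\alpha,\qquad(\del_t+\mu)v=F-q,
\end{equation}
where $q=2\re\dv\alpha$. Setting $\beta=\del\alpha$, we have
\begin{gather}
g=\hat g_t+\del\dbar v+L\alpha,\qquad T_{ij\bar k}=\del_{\bar k}\beta_{ij},\label{eq: decomp}\\
\Box v=F-\mu v-n+\tr_g\hat g_t .\label{eq: boxv}
\end{gather}
\end{lem}

\begin{proof}
Solve $(\del_t+\mu)a=-\tau$ with $a(0)=\alpha_0$. Then solve the linear equation $(\Box+\mu)f=\dv a$ for a complex function $f$ with $f(0)=0$. The form $\alpha=a+\del f$ satisfies the first equation in \eqref{eq: gauge}, and the second is an ODE defining $v$.

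Since $L(\del\dv\alpha)=\del\dbar q$, the operator $\del_t+\mu$ takes both $g$ and $\hat g_t+\del\dbar v+L\alpha$ to $\del\dbar\log\det g-L\tau$. The two agree at $t=0$, and hence for all $t$. The formula for $T$ follows. Taking the trace gives $\Delta v=n-q-\tr_g\hat g_t$, which yields \eqref{eq: boxv}.
\end{proof}

Following \cite{S5}, we define the dilaton $\phi$ by
\[
(\Box+\mu)\phi=|T|^2,\qquad\phi(0)=0,
\]
and we put
\[
\xi=\tau-\tfrac12\del\phi,\qquad E=F-\phi .
\]

\begin{defn}
The weighted scalar curvature of a Hermitian metric $g$ and a real function $f$ is
\[
\mathcal S(g,f)=-\Delta(\log\det g-f)-\left|\tau-\tfrac12\del f\right|^2 .
\]
\end{defn}

On $X\times(\mathbb C/2\pi\sqrt{-1}\mathbb Z)$ let $\vartheta=dw+\alpha$ and $\omega_\epsilon=\omega+\epsilon^2\sqrt{-1}\vartheta\wedge\bar\vartheta$.

\begin{lem}\label{lem: collapse}
For $\lambda\in\mathbb R$, the function $\mathcal S(g_\epsilon,\phi-4\lambda\re w)$ equals
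\[
-\frac{\lambda^2}{\epsilon^2}+\Big(-\Delta(\log\det g-\phi)+\lambda q-|\xi-\lambda\alpha|^2\Big)-\epsilon^2|\dv\alpha|^2 .
\]
\end{lem}

\begin{proof}
Covectors pulled back from $X$ keep their length and are orthogonal to $\vartheta$, while $|\vartheta|^2=\epsilon^{-2}$. Since $\det g_\epsilon=\epsilon^2\det g$ and $\re w$ is pluriharmonic, the first term of $\mathcal S$ is $-\Delta(\log\det g-\phi)$. Applying $\del$ to
\[
\omega_\epsilon^n=\omega^n+n\epsilon^2\sqrt{-1}\vartheta\wedge\bar\vartheta\wedge\omega^{n-1}
\]
gives $\tau_\epsilon=\tau-\epsilon^2\,\overline{\dv\alpha}\,\vartheta$. Therefore
\[
\tau_\epsilon-\tfrac12\del(\phi-4\lambda\re w)=(\xi-\lambda\alpha)+(\lambda-\epsilon^2\,\overline{\dv\alpha})\vartheta ,
\]
and it remains to take the norm.
\end{proof}

The metrics $g_\epsilon$ are not pluriclosed in general. Their role is to produce the finite part above, whose evolution we compute directly on $X$. We call a constant \emph{uniform} if it depends only on $\omega_0$ and the fixed reference data. In particular it is independent of $t$ and $\lambda$.

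\section{Analytic preliminaries}\label{sec: prelim}

Let $R_{i\bar jk\bar l}=-g_{p\bar l}\del_{\bar j}\Gamma^p_{ik}$, $S_{k\bar l}=R_{j\bar jk\bar l}$, and $Q_{i\bar j}=T_{ik\bar p}\overline{T_{jk\bar p}}$. The next lemma is standard \cite{ST1}.

\begin{lem}\label{lem: ids}
A pluriclosed metric satisfies
\begin{enumerate}
\item $\del\dbar\log\det g-L\tau=-S+Q$,
\item $\dv\tau=-\frac12|T|^2$,
\item $\nabla_kT_{ij\bar k}=-(\del\tau)_{ij}$.
\end{enumerate}
\end{lem}

\begin{proof}
The pluriclosed condition reads $\nabla_{\bar l}T_{ij\bar k}-\nabla_{\bar k}T_{ij\bar l}=T_{ij\bar p}\overline{T_{kl\bar p}}$. One trace gives
\[
\nabla_{\bar k}T_{jk\bar i}=\nabla_{\bar i}\tau_j+Q_{j\bar i},
\]
and a second gives (2). The identity $R_{i\bar jk\bar l}-R_{k\bar ji\bar l}=-\nabla_{\bar j}T_{ik\bar l}$ and its conjugate give
\[
-\del_i\del_{\bar j}\log\det g=R_{i\bar jk\bar k}=S_{i\bar j}-\nabla_{\bar j}\tau_i-\overline{\nabla_{\bar k}T_{jk\bar i}},
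\]
which proves (1). By the first Bianchi identity, the cyclic sum over $i,j,k$ of $\nabla_kT^l_{ij}+T^p_{ij}T^l_{pk}$ vanishes. Contracting $l$ with $k$, two quadratic terms cancel and we get
\[
\nabla_kT^k_{ij}+\nabla_i\tau_j-\nabla_j\tau_i+T^p_{ij}\tau_p=0.
\]
This is (3).
\end{proof}

For a time dependent Hermitian metric $H$ on a holomorphic bundle, define the self-adjoint endomorphism
\[
\mathcal K_H=H^{-1}\dot H-g^{j\bar k}\del_{\bar k}(H^{-1}\del_jH).
\]
Commuting $\nabla_j$ and $\nabla_{\bar j}$ shows that every smooth section $e$ satisfies
\begin{equation}\label{eq: bochner}
\Box|e|^2=2\re\langle\dot e-\nabla_j\nabla_{\bar j}e,e\rangle-|\nabla e|^2-|\nb e|^2+\langle\mathcal K_He,e\rangle .
\end{equation}
The endomorphism $\mathcal K_H$ extends to duals and tensor products as a derivation. On $T^{1,0}X$ it equals $Q-\mu$, by Lemma~\ref{lem: ids}(1). Hence for a $(1,0)$ form
\begin{equation}\label{eq: Kform}
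\langle\mathcal K\eta,\eta\rangle=-|U\eta|^2+\mu|\eta|^2,\qquad (U\eta)_{p\bar j}:=\eta_i\overline{T_{ij\bar p}} .
\end{equation}

We write $(\nb\eta)_{p\bar j}=\nabla_{\bar j}\eta_p$, and $(T\cdot k)_i=T_{ij\bar p}k_{p\bar j}$ for a $(1,1)$ tensor $k$. Define
\[
\mathcal D\eta=\nabla_j\nabla_{\bar j}\eta-T\cdot\nb\eta .
\]
We have
\begin{equation}\label{eq: D}
(\mathcal D\eta)_i=\del_i\dv\eta-g^{j\bar k}\del_{\bar k}(\del\eta)_{ij},
\end{equation}
since both sides equal $g^{j\bar k}(\del_j\del_{\bar k}\eta_i-\Gamma^p_{ij}\del_{\bar k}\eta_p)$. In particular $\mathcal D\del f=\del\Delta f$. By \eqref{eq: gauge} and \eqref{eq: decomp},
\begin{equation}\label{eq: alpha}
(\del_t+\mu)\alpha=\mathcal D\alpha .
\end{equation}

\begin{lem}\label{lem: oneform}
Suppose $(\del_t+\mu)\eta=\mathcal D\eta-T\cdot k$, where $k$ is a Hermitian $(1,1)$ tensor. Then
\[
(\Box+\mu)|\eta|^2=-|\nabla\eta|^2-|\nb\eta+k+U\eta|^2+|k|^2+\langle k,L\eta\rangle .
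\]
When $k=0$, this also holds for forms with values in a bundle with $\mathcal K_H=0$.
\end{lem}

\begin{proof}
By \eqref{eq: bochner} and \eqref{eq: Kform}, the left hand side is
\[
-2\re\langle\nb\eta+k,U\eta\rangle-|\nabla\eta|^2-|\nb\eta|^2-|U\eta|^2 .
\]
Complete the square, using $2\re\langle\nb\eta,k\rangle=\langle k,L\eta\rangle$.
\end{proof}

\begin{prop}\label{prop: torsion}
Let $a_0=\sup_X|\alpha|^2(0)$ and $b_0=\sup_X|\beta|^2(0)$. Then
\[
|\alpha|^2\leq a_0e^{-\mu t},\qquad\phi\geq0,\qquad\phi+|\beta|^2\leq b_0 .
\]
If $\mu=0$, then $t|\beta|^2\leq a_0(8+2b_0)$. If $\mu=1$, then $\phi+|\beta|^2\leq Ce^{-t}$ for a uniform constant $C$.
\end{prop}

\begin{proof}
By \eqref{eq: alpha} and Lemma~\ref{lem: oneform},
\[
\Box(e^{\mu t}|\alpha|^2)\leq-e^{\mu t}|\nabla\alpha|^2,
\]
which gives the first bound. The maximum principle also gives $\phi\geq0$. By Lemma~\ref{lem: ids}(3),
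\[
(\del_t+\mu)\beta=-\del\tau=\nabla_k\nabla_{\bar k}\beta.
\]
Since $Q\geq0$ we have $\langle\mathcal K\beta,\beta\rangle\leq2\mu|\beta|^2$, so \eqref{eq: bochner} gives $\Box|\beta|^2\leq-|T|^2$. Thus $\Box(\phi+|\beta|^2)\leq0$.

Next, $\beta_{ij}=\nabla_i\alpha_j-\nabla_j\alpha_i+T^p_{ij}\alpha_p$, and so
\[
e^{\mu t}|\beta|^2\leq8e^{\mu t}|\nabla\alpha|^2+2a_0|T|^2 .
\]
It follows that $\Box W\leq0$, where
\[
W=\begin{cases}t|\beta|^2+8|\alpha|^2+2a_0|\beta|^2&\text{if }\mu=0,\\ e^t\big(|\beta|^2+\phi+8|\alpha|^2\big)+2a_0|\beta|^2&\text{if }\mu=1.\end{cases}
\]
This proves the last two assertions.
\end{proof}

\section{The scalar curvature estimate}\label{sec: scalar}

This section contains the main estimate. No positivity of $\hat\omega_t$ is used. Let $\mathcal V=\log\det g-\phi$. This function is only locally defined, but $\del\dbar\mathcal V$ and $\dot{\mathcal V}=\dot E$ are global. By \eqref{eq: flow}, its trace, and Lemma~\ref{lem: ids}(2),
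\begin{equation}\label{eq: V}
\del\dbar\mathcal V=h+\mu g+L\xi,\qquad\Box\mathcal V=\mu(\phi-n).
\end{equation}
So the finite part in Lemma~\ref{lem: collapse} is $\mathcal R_\lambda+\lambda\phi+\mu(\phi-n)$, where
\[
\mathcal R_\lambda:=-\dot E+\lambda(q-\phi)-|\xi-\lambda\alpha|^2 .
\]

\begin{lem}\label{lem: evol}
Along the flow,
\begin{align}
(\Box+\mu)\dot E&=-|h|^2-\langle h,L\xi\rangle,\label{eq: evE}\\
(\Box+\mu)(q-\phi)&=-\langle h,L\alpha\rangle,\label{eq: evq}\\
(\del_t+\mu)\xi&=\mathcal D\xi-T\cdot h.\label{eq: evxi}
\end{align}
\end{lem}

\begin{proof}
Differentiate the second equation of \eqref{eq: V} in $t$ and substitute the first:
\[
\Box\dot E=\mu\dot\phi-\langle h,\del\dbar\mathcal V\rangle=\mu(\dot\phi-\tr_gh)-|h|^2-\langle h,L\xi\rangle .
\]
Since $\tr_gh-\dot\phi=\dot E$, this is \eqref{eq: evE}.

By \eqref{eq: gauge} and Lemma~\ref{lem: ids}(2),
\[
(\del_t+\mu)\dv\alpha=-\langle\nb\alpha,h\rangle+\tfrac12|T|^2+\Delta\dv\alpha .
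\]
Take twice the real part and subtract the equation for $\phi$ to get \eqref{eq: evq}.

Finally, \eqref{eq: flow} gives $(\del_t+\mu)T_{ij\bar k}=-\del_{\bar k}(\del\tau)_{ij}$. Taking the trace and using \eqref{eq: D},
\[
(\del_t+\mu)\tau=-T\cdot h+\mathcal D\tau-\del\dv\tau=\mathcal D\tau-T\cdot h+\tfrac12\del|T|^2 .
\]
Since $(\del_t+\mu)\del\phi=\mathcal D\del\phi+\del|T|^2$, the last term cancels in the equation for $\xi$.
\end{proof}

Since $\phi$ is bounded, Theorem~\ref{thm: introEst} is a consequence of the next result.

\begin{thm}\label{thm: harnack}
Let $\lambda\in\mathbb R$ and $\eta=\xi-\lambda\alpha$. Then
\[
(\Box+\mu)\mathcal R_\lambda=|\nabla\eta|^2+|\nb\eta+h+U\eta|^2 .
\]
Hence $\mathcal R_\lambda\geq-C_0(1+\lambda^2)e^{-\mu t}$ for a uniform constant $C_0$. In particular,
\begin{equation}\label{eq: key}
\dot E\leq\lambda(q-\phi)+C_0(1+\lambda^2)e^{-\mu t}\qquad\text{for all }\lambda\in\mathbb R .
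\end{equation}
\end{thm}

\begin{proof}
By \eqref{eq: evE} and \eqref{eq: evq},
\[
(\Box+\mu)\big(-\dot E+\lambda(q-\phi)\big)=|h|^2+\langle h,L\eta\rangle .
\]
By \eqref{eq: alpha} and \eqref{eq: evxi}, Lemma~\ref{lem: oneform} applies to $\eta$ with $k=h$. Subtracting gives the identity. At $t=0$, the function $\mathcal R_\lambda$ is a quadratic polynomial in $\lambda$ with smooth coefficients, so the lower bound follows from the maximum principle.
\end{proof}

\begin{cor}\label{cor: C0}
Let $\mu=1$. There is a uniform constant $C$ such that
\[
F\leq C,\qquad v\leq C\lambda-\frac F\lambda\quad\text{for all }\lambda\geq1 .
\]
\end{cor}

\begin{proof}
Integrating \eqref{eq: key} with $\lambda=0$ bounds $E$ from above, and hence also $F$. By \eqref{eq: gauge} we have $\dot v+v=E-(q-\phi)$. So for $\lambda\geq1$, \eqref{eq: key} gives
\[
(\del_t+1)\Big(v+\frac E\lambda\Big)\leq\Big(1+\frac1\lambda\Big)E+2C_0\lambda\leq C\lambda .
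\]
Integrate in $t$ at a fixed point of $X$, and use $0\leq\phi\leq b_0$.
\end{proof}

\section{Estimates for the metric}\label{sec: metric}

Define the continuous function
\[
\Lambda(x,t)=\max_{0\neq\zeta\in\Lambda^{1,0}_xX}\frac{|\zeta|^2_{g}}{|\zeta|^2_{\hat g_0}} .
\]
Then $g\geq\Lambda^{-1}\hat g_0$, and so
\begin{equation}\label{eq: Flower}
\Lambda\leq\tr_g\hat g_0,\qquad F\geq-n\log\Lambda-C,\qquad g\leq Ce^F\Lambda^{n-1}\hat g_0 .
\end{equation}

\begin{lem}\label{lem: schwarz}
There is a constant $C_1$, depending only on $\hat g_0$, with the following property. Suppose $u$ is smooth near $(x_0,t_0)$, where $t_0>0$, and $\log\Lambda-u$ has a local maximum there relative to $\{t\leq t_0\}$. Then
\[
\Box u\leq\mu+C_1\tr_g\hat g_0\qquad\text{at }(x_0,t_0).
\]
\end{lem}

\begin{proof}
Choose $\zeta$ realizing $\Lambda(x_0,t_0)$. Extend it with constant coefficients in one of finitely many fixed, relatively compact charts. By \eqref{eq: bochner} and \eqref{eq: Kform}, $\Box|\zeta|_g^2\leq-|\nabla\zeta|^2+\mu|\zeta|_g^2$. As $\zeta$ is holomorphic, $\big|\del|\zeta|_g^2\big|\leq|\zeta|_g|\nabla\zeta|$. Hence $\Box\log|\zeta|_g^2\leq\mu$. Moreover, $\del\dbar\log|\zeta|^2_{\hat g_0}\leq C_1\hat g_0$ by compactness. The smooth function
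\[
\log|\zeta|^2_g-\log|\zeta|^2_{\hat g_0}-u
\]
also has a maximum at $(x_0,t_0)$, so applying $\Box$ to it gives a non-negative number there.
\end{proof}

We allow the reference forms to degenerate along a subvariety, using Tsuji's barrier \cite{Ts}.

\begin{thm}\label{thm: metric}
Let $\mu=1$, and suppose that the flow exists on $[0,t_2)$, where $t_2\leq\infty$. Let $X^\circ\subset X$ be Zariski open, and let $\psi\leq0$ be a smooth function on $X^\circ$ tending to $-\infty$ along $X\setminus X^\circ$. Suppose that for some $c>0$ and $0\leq t_1<t_2$,
\[
\hat\omega_t+\ddb\psi\geq c\,\hat\omega_0\qquad\text{on }X^\circ\times[t_1,t_2).
\]
Then there is a constant $C$ such that on $X^\circ\times[t_1,t_2)$,
\[
C^{-1}e^{C\psi}\hat g_0\leq g\leq Ce^{-C\psi}\hat g_0.
\]
\end{thm}

\begin{proof}
Fix $A\geq1$ with $Ac\geq C_1+1$, and let $Z=\log\Lambda-A(v-\psi)$. For $t_1\leq t'<t_2$, the function $Z$ attains a maximum on $X^\circ\times[t_1,t']$. At time $t_1$ it is bounded from above. At a later maximum, Lemma~\ref{lem: schwarz} and \eqref{eq: boxv} give
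\[
A\big(F-v-n+c\tr_g\hat g_0\big)\leq1+C_1\tr_g\hat g_0 .
\]
By \eqref{eq: Flower}, this implies $\Lambda\leq An\log\Lambda+Av+C$. Since $\psi\leq0$, we have $Av\leq\log\Lambda-Z$. Thus at the maximum
\[
Z\leq(An+1)\log\Lambda-\Lambda+C\leq C' .
\]
So $Z\leq C$ on $X^\circ\times[t_1,t_2)$. Now Corollary~\ref{cor: C0} and \eqref{eq: Flower} give, at every point and for every $\lambda\geq1$,
\[
\log\Lambda\leq Av-A\psi+C\leq\frac{An}{\lambda}\log\Lambda-A\psi+C\lambda .
\]
Take $\lambda=2An$. Then $\log\Lambda\leq C-2A\psi$, which is the lower bound for $g$. The upper bound follows from \eqref{eq: Flower} and $F\leq C$.
\end{proof}

\section{Higher order estimates and existence of solutions}\label{sec: exist}

The next proposition is a local form of the regularity theory in \cite{S1, JS, GJS}.

\begin{prop}\label{prop: reg}
Let $g$ be a pluriclosed solution of \eqref{eq: flow} on $B_1\times[-\delta,0]\subset\mathbb C^n\times\mathbb R$. Let $\beta$ be a $(2,0)$ form with $T_{ij\bar k}=\del_{\bar k}\beta_{ij}$ and $(\del_t+\mu)\beta=-\del\tau$. Suppose that $N^{-1}\leq(g_{i\bar j})\leq N$ and $|\beta|\leq N$. Then each derivative of $g$ and $\beta$ is bounded on $B_{1/2}\times[-\delta/2,0]$ in terms of $n,N,\delta$ and its order.
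\end{prop}

\begin{proof}
Multiplying $g$ and $\beta$ by $e^{\mu t}$ and changing the time variable, we may assume $\mu=0$. On the holomorphic bundle $T^{1,0}\oplus\Lambda^{1,0}$ define a metric $G$ by
\[
|(Y,\zeta)|_G^2=|Y|^2+|\eta|^2,\qquad\eta_i=\zeta_i+Y^k\beta_{ki}.
\]
It is uniformly equivalent to the Euclidean metric, and $g^{-1}$ is one of its blocks.

We claim that $\mathcal K_G=0$. Let $e=(Y,\zeta)$ be holomorphic and independent of time. Then $\nabla_{\bar j}\eta_i=Y^kT_{ki\bar j}$, so $|\nb\eta|^2=\langle QY,Y\rangle$. By Lemma~\ref{lem: ids}(3),
\[
\dot\eta_i-\nabla_j\nabla_{\bar j}\eta_i=T_{ik\bar j}\nabla_jY^k.
\]
Adding the formulas \eqref{eq: bochner} for $Y$ and $\eta$, we find
\[
\Box|e|_G^2=-|\nabla\eta|^2-\sum_{j,k}\big|\nabla_jY^k-(U\eta)_{j\bar k}\big|^2 .
\]
On the other hand, \eqref{eq: bochner} for $G$ gives $\Box|e|^2_G=-|\nabla^Ge|^2+\langle\mathcal K_Ge,e\rangle$. Fix the value of $e$ at a point, and maximize over its first derivatives there. The first expression has maximum $0$, and the second has maximum $\langle\mathcal K_Ge,e\rangle$. This proves the claim.

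Let $\Upsilon=G^{-1}\del G$ in the coordinate frame, regarded as an endomorphism valued $(1,0)$ form. By the claim and the second Bianchi identity,
\[
\dot\Upsilon_i=\nabla_i(G^{-1}\dot G)=\nabla_i\nabla_{\bar j}\Upsilon_j=(\mathcal D\Upsilon)_i .
\]
So $f=|\Upsilon|^2$ satisfies $\Box f\leq0$, by Lemma~\ref{lem: oneform}.

Let $k$ be the trace of the matrix $G$, and put $u=1+\sup k-k$. Applying \eqref{eq: bochner} to the coordinate frame gives $\Box u\geq cf$. Also $|\del u|^2\leq Cf$ and $1\leq u\leq C$. Let $\rho$ be a cutoff function vanishing near the parabolic boundary. At a positive maximum of $\rho^2f/u$ we have $\del\log f=\del\log u-2\del\log\rho$, and
\[
0\leq|\del\log f|^2-\frac{cf}{u}-|\del\log u|^2+\frac C{\rho^2}\leq-c'f+\frac{C\sqrt f}{\rho}+\frac C{\rho^2}.
\]
Hence $\rho^2f\leq C$ everywhere.

The equation $\mathcal K_G=0$ says that $\Box G=-g^{j\bar k}\del_{\bar k}G\,G^{-1}\del_jG$, and the right hand side is now locally bounded. The Krylov--Safonov estimate bounds $G$ in a parabolic H\"older space. Interior $W^{2,1}_p$ and Schauder estimates then bound all derivatives of $G$, and hence of $g$ and $\beta$.
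\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $[0,s)$ be the maximal interval of existence of \eqref{eq: PCF}. Clearly $s\leq t^*$. Suppose $s<t^*$. By convexity and Lemma~\ref{lem: cone}, the Aeppli class $[\omega_0]-2\pi s\,c_1(X)$ contains a K\"ahler form. By the $\del\dbar$-lemma, two closed forms in one Aeppli class differ by $\ddb$ of a function. So we can choose $\Omega$ with $\hat\omega_0+s\chi>0$.

The flow with $\mu=1$ exists on $[0,t_2)$, where $t_2=\log(1+s)$. The forms
\[
\hat\omega_t=e^{-t}\big(\hat\omega_0+(e^t-1)\chi\big)
\]
are positive for $t\in[0,t_2]$. Theorem~\ref{thm: metric}, with $\psi=0$ and $t_1=0$, shows that $g$ is uniformly equivalent to $\hat g_0$. By Propositions~\ref{prop: torsion} and~\ref{prop: reg}, all derivatives of $g$ are bounded. Thus $g$ converges smoothly to a pluriclosed metric as $t\to t_2$. Short time existence extends the flow, contradicting the maximality of $s$.
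\end{proof}

\section{Applications to canonical metrics}\label{sec: canon}

If $K_X$ is nef then $t^*=\infty$, so in both parts of Theorem~\ref{thm: conv} the flow exists for all time.

\subsection{Minimal manifolds of general type}

Let $K_X$ be nef and big, with ample locus $X^\circ$. We use two known facts. By \cite{Bo}, there is a function $\psi\leq0$, smooth on $X^\circ$ and tending to $-\infty$ along its complement, such that $\chi+\ddb\psi\geq2c\,\hat\omega_0$ for some $c>0$. By \cite{BEGZ}, there is a unique $\chi$-plurisubharmonic function $u$ whose non-pluripolar Monge-Amp\`ere measure equals $e^u\Omega$ and has total mass $\int_X\chi^n$. The singular K\"ahler-Einstein metric is $\chi+\ddb u$.

\begin{proof}[Proof of Theorem~\ref{thm: conv}(1)]
Take $\mu=1$. Since $\hat\omega_t\to\chi$, Theorem~\ref{thm: metric} applies for large $t_1$. Together with Proposition~\ref{prop: reg}, it bounds $g$, $g^{-1}$ and all their derivatives on compact subsets of $X^\circ$, uniformly in time.

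By \eqref{eq: key}, the function $E+C_0e^{-t}$ is non-increasing in $t$. By Proposition~\ref{prop: torsion}, $\phi\to0$. So $E$ and $F$ converge on $X^\circ$ to a smooth function $u$, which is bounded from above. Taking $\lambda=\pm1$ in \eqref{eq: key} gives
\[
|q-\phi|\leq-\dot E+2C_0e^{-t}.
\]
Hence $\int_0^\infty|q-\phi|\,dt$ is locally bounded on $X^\circ$. From $\dot v+v=E-(q-\phi)$ it follows that $v\to u$ pointwise, with locally uniform bounds. Since also $\alpha\to0$, equation \eqref{eq: decomp} shows that $\omega\to\chi+\ddb u$ as currents on $X^\circ$. The convergence is therefore locally smooth, and $(\chi+\ddb u)^n=e^u\Omega$ there.

Being bounded from above, $u$ extends to a $\chi$-plurisubharmonic function on $X$. It remains to compute its mass. The form $\varpi$ of \eqref{eq: symp} is cohomologous to $\hat\omega_t$, and $\varpi^n=(1+O(|\beta|^2))\omega^n$. By Proposition~\ref{prop: torsion} and dominated convergence,
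\[
\int_Xe^u\Omega=\lim_{t\to\infty}\int_X\omega^n=\lim_{t\to\infty}\int_X\hat\omega_t^n=\int_X\chi^n .\qedhere
\]
\end{proof}

\subsection{Calabi-Yau manifolds}

Suppose $c_1(X)=0$, and take $\mu=0$. By Yau's theorem \cite{Y} we may choose $\hat g_0$ Ricci-flat. Let $\Omega=\hat\omega_0^n$, so that $\hat g_t=\hat g_0$.

\begin{lem}\label{lem: CYq}
There is a uniform constant $C$ such that $|F|+|q|+|\dot v|\leq C$.
\end{lem}

\begin{proof}
By \eqref{eq: V} we have $\Box E=0$, so $E$ and $F$ are bounded. Moreover, $\del E$ solves \eqref{eq: alpha}. Hence $\xi'=\xi-\frac12\del E=\tau-\frac12\del F$ solves \eqref{eq: evxi}. Equation \eqref{eq: flow} now says $h=-L\xi'$. So Lemma~\ref{lem: oneform} and \eqref{eq: evq} give
\[
\Box\big(\lambda(q-\phi)-|\xi'-\lambda\alpha|^2\big)\geq0 .
\]
Taking $\lambda=\pm1$ bounds $q$, and $\dot v=F-q$.
\end{proof}

Integrating in time no longer gives a uniform bound for $v$, so we argue at each fixed time. Let $\bar v(t)$ be the average of $v$ with respect to $\hat\omega_0^n$, and let $N(t)=2+\sup_X\tr_{\hat g_0}g$.

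\begin{prop}\label{prop: CYosc}
There is a uniform constant $C$ such that
\[
-C\leq v-\bar v\leq C\sqrt{\log N}.
\]
\end{prop}

\begin{proof}
By Stokes' theorem, $\int_X\omega\wedge\hat\omega_0^{n-1}=\int_X\hat\omega_0^n$. Since $|\alpha|^2_{\hat g_0}\leq a_0\tr_{\hat g_0}g$, both $\tr_{\hat g_0}g$ and $|\alpha|_{\hat g_0}$ are uniformly bounded in $L^1$. Now
\[
\Delta_{\hat g_0}v=\tr_{\hat g_0}g-n-2\re\dv_{\hat g_0}\alpha .
\]
The Green function of $\hat g_0$ and its gradient are integrable. Hence $\|v-\bar v\|_{L^1}\leq C$. In what follows we use coordinate balls $B_2$ of uniform size, centered at a given point.

For the lower bound we follow B\l ocki \cite{Bl} and Sz\'ekelyhidi \cite{Sz}. Center the ball at a minimum of $v$. Put $u=v+\delta|z|^2$, where $0<\delta<1$ is uniform and $\delta\,\mathrm{Id}\leq\hat g_0$. Let $P\subset B_1$ be the set where $u$ has a supporting plane on $B_1$ of slope less than $\delta/2$. The Alexandrov-Bakelman-Pucci inequality gives
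\[
\int_P\det D^2u\geq c\,\delta^{2n}.
\]
On $P$ we have $D^2u\geq0$ and $0\leq\del\dbar u\leq\hat g_0+\del\dbar v$, so $\tr_g\del\dbar u\leq n-q\leq C$. Therefore
\[
\det D^2u\leq C(\det\del\dbar u)^2\leq C(\det g)^2\leq C\qquad\text{on }P.
\]
Thus the measure of $P$ is bounded from below. Since $v\leq\min v+1$ on $P$, the $L^1$ bound gives $\min v\geq\bar v-C$.

For the upper bound, center the ball at any point, and let $Z=z^j\del_j$. We first prove the Lelong-Skoda type estimate
\begin{equation}\label{eq: lelong}
\int_{B_{1/2}}|Z|_g^2\,|z|^{-2n}\leq C .
\end{equation}
For $0<\delta<1$, let $u_\delta=\log(|z|^2+\delta)$ on $B_{1/2}$. Outside $B_{1/2}$, let $u_\delta$ be a regularized maximum of this function and $u_*=8|z|^2-5$. Then $u_\delta$ is smooth and plurisubharmonic, and it equals $u_*$ outside $B_1$. As $\del\dbar\omega=0$, integration by parts gives
\[
\int_{B_2}\omega\wedge(\ddb u_\delta)^{n-1}=\int_{B_2}\omega\wedge(\ddb u_*)^{n-1}\leq C .
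\]
Away from the origin, $\omega\wedge(\ddb\log|z|^2)^{n-1}$ has density $c_n|Z|_g^2|z|^{-2n}$. So \eqref{eq: lelong} follows from Fatou's lemma.

Since $g>0$, equation \eqref{eq: decomp} gives
\[
\sum_j\del_j\del_{\bar j}v\geq-C-2\re\sum_j\del_{\bar j}\alpha_j.
\]
By the divergence theorem, the mean $m(r)$ of $v$ over $\del B_r$ satisfies
\[
m'(r)\geq-Cr-Cr^{-2n}\int_{\del B_r}|\alpha(Z)| .
\]
Integrate in $r$, and use the $L^1$ bound together with $|\alpha(Z)|\leq\sqrt{a_0}\,|Z|_g$. This yields
\[
v(0)-\bar v\leq C+C\int_{B_{1/2}}|Z|_g\,|z|^{-2n}.
\]
The region $|z|\leq\frac12N^{-1/2}$ contributes at most $C$, because $|Z|_g\leq C\sqrt N|z|$. By \eqref{eq: lelong} and the Cauchy-Schwarz inequality, the rest contributes at most $C\sqrt{\log N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: conv}(2)]
Consider a maximum of $\log\Lambda-(C_1+1)(v-\bar v)$ on $X\times[0,t']$. If it occurs at a positive time, then Lemma~\ref{lem: schwarz}, equation \eqref{eq: boxv} and Lemma~\ref{lem: CYq} give $\tr_g\hat g_0\leq C$ there. The same bound is clear at time zero. Let $N'=\sup_{[0,t']}N$. By Proposition~\ref{prop: CYosc},
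\[
\log\Lambda\leq C\sqrt{\log N'}\qquad\text{on }X\times[0,t'].
\]
By \eqref{eq: Flower}, $\log N'\leq C\sqrt{\log N'}$. So $N'$ and $\Lambda$ are bounded independently of $t'$. Proposition~\ref{prop: reg} now bounds all derivatives of $g$ and $\beta$ for all time.

Fix $t_0\geq0$. Since $\beta(t_0)$ is $\del$-exact, Hodge theory and $L^p$ estimates for $\hat g_0$ give a form $\alpha'$ with
\[
\del\alpha'=\beta(t_0),\qquad\sup|\alpha'|\leq C\sup|\beta(t_0)|.
\]
Restart the first equation of \eqref{eq: gauge} at time $t_0$ from $\alpha'$. This leaves $\beta$ unchanged, so \eqref{eq: alpha} and the proof of Proposition~\ref{prop: torsion} still apply. We obtain
\[
(t-t_0)\sup|\beta(t)|^2\leq C\sup|\beta(t_0)|^2
\]
with $C$ independent of $t_0$. Thus $\beta$ decays exponentially. By interpolation so do its derivatives, and in particular $T$.

Since $\Box F=|T|^2$, the parabolic Harnack inequality gives
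\[
\osc F(t+1)\leq\theta\osc F(t)+Ce^{-ct}
\]
for a uniform $\theta<1$. By interpolation again, $h=\del\dbar F-L\tau$ decays exponentially in every $C^k$ norm. So $g$ converges exponentially to a metric with $\beta=0$ and $F$ constant. By \eqref{eq: symp}, this metric is K\"ahler and cohomologous to $\hat\omega_0$. It equals $\hat g_0$ by Calabi's uniqueness theorem.
\end{proof}

\section{The generalized K\"ahler-Ricci flow}\label{sec: GK}

A generalized K\"ahler structure consists of a metric $g$ and orthogonal complex structures $I,J$ such that $H=d^c_I\omega_I=-d^c_J\omega_J$ is closed. Streets--Tian \cite{ST3} showed that the pluriclosed flow of $(g,I)$ preserves this condition, provided $J$ evolves by $\del_tJ=\mathcal L_VJ$. Here $V$ is a fixed multiple of the difference of the two Lee vector fields. This is the generalized K\"ahler-Ricci flow, in the gauge in which $I$ is fixed.

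\begin{cor}
Let $(X,g,I,J)$ be a compact generalized K\"ahler manifold such that $(X,I)$ admits a K\"ahler metric. Then the generalized K\"ahler-Ricci flow exists on $[0,t^*(\omega_I))$. Moreover:
\begin{enumerate}
\item If $[\omega_I]=2\pi c_1(X,I)$, the normalized flow $e^tg(1-e^{-t})$ exists for all $t\geq0$.
\item If $c_1(X,I)=0$, then $(g,I,J)$ converges smoothly to a structure with $H=0$ and $g$ Ricci-flat.
\end{enumerate}
\end{cor}

\begin{proof}
The tensor $J$ is orthogonal, and it is parallel for its Bismut connection. Hence its Levi-Civita derivative is a bilinear expression in $H$ and $J$. So all derivatives of $J$ are controlled by those of $g$, and $J$ persists for as long as $g$ does. The existence statement and (1) now follow from Theorem~\ref{thm: main}.

In case (2), Theorem~\ref{thm: conv} shows that $H$ and its derivatives decay exponentially. The same is then true of $V$ and $\del_tJ$, so $J$ converges smoothly.
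\end{proof}

Part (1) extends the long time existence theorem of \cite{ASU} from invariant data on toric Fano manifolds to arbitrary data on arbitrary Fano manifolds.

\end{document}
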